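\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\title[Gopakumar--Vafa invariants of free quotients]
{Gopakumar--Vafa invariants of free quotients and a virtual Riemann--Hurwitz formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective Calabi--Yau threefold and let $G$ be a finite group acting freely on $X$. The genus zero Gopakumar--Vafa invariants of $X/G$ are determined by those of $X$ because rational curves lift. Curves of higher genus need not lift.

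We show that, in all genera and all curve classes, the Ionel--Parker curve counts of the quotients $X/K$ for $K\leq G$ are the numbers of $K$-orbits in a single virtual $G$-set, and that the stabilizer of an element of genus $g$ acts freely on a surface of genus $g$. It follows that $|G|$ divides $(g-1)n_{g,\beta}(X)$ for every invariant class $\beta$. For $G=\Z/p$, we obtain congruences between the genus $h$ invariants of $X/G$ and the genus $1+p(h-1)$ invariants of $X$. The proof uses $K$-theoretic localization on moduli spaces of stable pairs and the monodromy of stable maps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Integer curve counts on Calabi--Yau threefolds}

Let $Y$ be a smooth projective Calabi--Yau threefold. Its Gromov--Witten invariants are encoded by the Gopakumar--Vafa (GV) invariants $n_{g,\gamma}(Y)$, for $g\geq 0$ and $\gamma\in H_2(Y,\Z)$. Ionel--Parker \cite{ip} proved that these are integers, and Doan--Ionel--Walpuski \cite{diw} proved that they vanish for fixed $\gamma$ and large $g$.

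Ionel--Parker also introduced a second system of integers $e_{g,\gamma}(Y)$. These are defined by writing the Gromov--Witten series of $Y$ as if $Y$ contained exactly $e_{g,\gamma}(Y)$ smooth isolated curves of genus $g$ and class $\gamma$, each contributing the local series computed by Bryan--Pandharipande \cite{bp}. The two systems determine each other by a universal unitriangular transformation with integer entries, see Section \ref{elem}.

\subsection{Curve counts on free quotients}

Let a finite group $G$ act freely on a Calabi--Yau threefold $X$. For every subgroup $K\leq G$, the quotient $X_K:=X/K$ is Calabi--Yau. How are the invariants of the threefolds $X_K$ related?

In genus zero the answer is classical: a rational curve on $X_K$ has $|K|$ lifts to $X$. Aspinwall--Morrison \cite{am} observed, for quotients of the quintic, that the genus one invariants carry further information. If all curves were smooth, isolated and disjoint, then the curves on $X_K$ would be the $K$-orbits of curves on $X$, and their genera would be given by the Riemann--Hurwitz formula. In reality curves are singular and move in families, and a $K$-invariant stable map to $X$ need not be an \'etale cover of a stable map to $X_K$. We prove that the naive picture nevertheless holds for the virtual counts.

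Let $\Sigma_g$ be the closed oriented surface of genus $g$. Actions on $\Sigma_g$ are always assumed to preserve the orientation.

\begin{defn}\label{curveset}
A \textit{curve set} is a finite $G$-set $E$ in which every element $x$, with stabilizer $G_x$, is given a genus $g(x)\geq 0$ and a nonzero effective class $\gamma(x)\in H_2(X_{G_x},\Z)$. We require that these data are $G$-equivariant and that $G_x$ admits a free action on $\Sigma_{g(x)}$.

For $K\leq G$, put $K_x:=K\cap G_x$. The orbit $Kx$ has genus and class
\[
g(Kx):=1+\frac{g(x)-1}{|K_x|},\qquad \gamma(Kx):=\pi_*\pi^*\gamma(x)\in H_2(X_K,\Z),
\]
where we pull back along $X_{K_x}\to X_{G_x}$ and push forward along $X_{K_x}\to X_K$.

A \textit{virtual curve set} is a formal $\Z$-linear combination of isomorphism classes of transitive curve sets with finitely many terms of each degree.
\end{defn}

A $G$-invariant finite collection of disjoint smooth curves on $X$ is a curve set, and $g(Kx)$ and $\gamma(Kx)$ are then the genus and the class of the image of $x$ in $X_K$. Orbit counts extend to virtual curve sets by linearity. Our main result is:

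\begin{thm}\label{main}
Let a finite group $G$ act freely on a smooth projective Calabi--Yau threefold $X$. There is a unique virtual curve set $\EE$ such that
\[
e_{h,\gamma}(X_K)=\#\{K\text{-orbits in }\EE\text{ of genus }h\text{ and class }\gamma\}
\]
for every subgroup $K\leq G$, every $h\geq 0$, and every nonzero $\gamma\in H_2(X_K,\Z)$.
\end{thm}

By uniqueness, $\EE$ is unchanged under deformations of $X$ together with its action. No primitivity or transversality assumption is made, and classes which differ by torsion are kept apart.

\subsection{Congruences for GV invariants}

For a finite group $H$, let $m_g(H)$ be the least common multiple of the orders of the subgroups of $H$ which admit a free action on $\Sigma_g$. It divides both $|H|$ and $g-1$. Theorem \ref{main} implies a virtual form of the Riemann--Hurwitz formula.

\begin{thm}\label{rh}
Let $X$ and $G$ be as in Theorem \ref{main}, and let $0\neq\beta\in H_2(X,\Z)$ have stabilizer $G_\beta$. For every $g\geq 0$, the invariant $n_{g,\beta}(X)$ is divisible by $|G_\beta|/m_g(G_\beta)$. In particular,
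\[
(g-1)\,n_{g,\beta}(X)\equiv 0 \pmod{|G_\beta|}.
\]
\end{thm}

The conclusion holds on the whole deformation class of $X$, so it is an obstruction to the existence of a free action on any member of that class. The factor $g-1$ cannot be dropped: some quintics have a free action of $(\Z/5)^2$, and the quintic has $n_{6,5}=10$ \cite{kkv}. The first assertion is stronger than the second. For instance, the quaternion group $Q_8$ acts freely on an intersection of four quadrics in $\mathbb{P}^7$ \cite{bea} and $m_1(Q_8)=4$, so all genus one GV invariants of such intersections are even.

The next result compares invariants of different genera. Fix an ample line bundle on $X/G$ and measure degrees on $X$ by its pullback. Let $N_g(X,d)$ and $N_g(X/G,d)$ be the sums of the genus $g$ GV invariants over all classes of degree $d$.

\begin{thm}\label{cong}
Assume that $G$ has prime order $p$. Let $h\geq 1$, and let $d\geq 1$ be prime to $p$. Then $N_h(X,d)$ is divisible by $p$, and
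\[
N_{1+p(h-1)}(X,pd)\equiv N_h(X/G,d)-\frac{N_h(X,d)}{p}\pmod p.
\]
\end{thm}

The proof of Theorem \ref{main} has four steps.
\smallskip

\textbf{Step 1.} In Section \ref{elem}, we study the local series $Z_g$ of a curve of genus $g$. By Pardon's theorem \cite{pa}, the stable pair series of $X_K$ is a product of such series with exponents $e_{g,\gamma}(X_K)$. We need to factor the series of all the $X_K$ simultaneously.
\smallskip

\textbf{Step 2.} In Section \ref{burn}, we identify the fixed loci of a free action on a moduli space of stable pairs with the moduli spaces of the quotient. In the $K$-theoretic localization formula, the virtual normal bundle then cancels exactly. This shows that the series of the $X_K$ satisfy the congruences which characterize the Burnside ring.
\smallskip

\textbf{Step 3.} In Section \ref{mono}, we pass to Gromov--Witten theory and use M\"obius inversion to isolate the stable maps with full monodromy. This restricts the stabilizers which can occur in a given genus.
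\smallskip

\textbf{Step 4.} In Section \ref{proofs}, we construct $\EE$ by induction on the degree and descending induction on the stabilizer. We then deduce Theorems \ref{rh} and \ref{cong}.
\smallskip

Enumerative problems with answers in the Burnside ring were studied by Brazelton \cite{br}, for zeros of equivariant sections of vector bundles. Bryan--Pietromonaco \cite{bpi} proposed GV invariants which count curves invariant under an involution with fixed curves. We are not aware of an earlier form of Theorems \ref{main}--\ref{cong} in positive genus.

\subsection{Further directions}

We do not treat actions with fixed points. For these, the eigenspaces of the virtual normal bundle can have different ranks, and the cancellation in Step 2 fails. The statement of Theorem \ref{main} also makes sense for free symplectic actions on symplectic Calabi--Yau $6$-manifolds, but our proof needs stable pairs and does not cover that case.

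\section{Preliminaries}

\subsection{Notations and conventions}\label{not}

We work over $\mathbb{C}$. A smooth projective threefold $Y$ is \textit{Calabi--Yau} if its canonical bundle is trivial and $H^1(Y,\OO_Y)=0$. By the holomorphic Lefschetz formula, an automorphism of $Y$ without fixed points preserves the holomorphic volume form. Hence free quotients of $Y$ are Calabi--Yau.

Let $\Gamma(Y)\subset H_2(Y,\Z)$ be the monoid of effective classes. It has finitely many elements of each degree. Let $R(Y)$ be the ring of series $\sum_{\gamma\in\Gamma(Y)}f_\gamma v^\gamma$ with $f_\gamma\in\Z((q))$. For $f\in R(Y)$ with $f_0=0$, put
\[
\Exp(f):=\exp\Big(\sum_{k\geq 1}\frac{\psi_k f}{k}\Big)\in R(Y),\qquad \psi_k(q^nv^\gamma):=q^{kn}v^{k\gamma}.
\]
We use the same notation for series in one variable $t$ in place of the $v^\gamma$. We set
\[
y:=2-q-q^{-1}.
\]
Then $\Z[y]$ is the ring of Laurent polynomials invariant under $q\mapsto q^{-1}$. For $b\in\Z$, the lowest term of $y^b\in\Z((q))$ is $\pm q^{-b}$. Under the substitution $q=e^{iu}$, we have $y=(2\sin(u/2))^2$.

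Let $X$ and $G$ be as in Theorem \ref{main}, and write $\Gamma_K:=\Gamma(X_K)$. For $L\leq K$, we denote the \'etale cover $X_L\to X_K$ by $\pi$. Degrees on $X_K$ are taken with respect to the pullback of a fixed ample line bundle on $X_G$. The \textit{weight} of $\gamma\in\Gamma_K$ is
\[
\|\gamma\|:=|K|\deg\gamma.
\]
The pullback $\pi^*:\Gamma_K\to\Gamma_L$ preserves weights. The pushforward $\pi_*:\Gamma_L\to\Gamma_K$ multiplies them by $[K:L]$.

\subsection{Free actions on surfaces}\label{surf}

For a finite group $H$, let $h(H)$ be the least $h$ such that $H$ is a quotient of $\pi_1(\Sigma_h)$. Then $H$ is a quotient of $\pi_1(\Sigma_h)$ for all $h\geq h(H)$. By covering theory, $H$ acts freely on $\Sigma_g$ if and only if $g-1=|H|(h-1)$ for some $h\geq h(H)$.

Thus every transitive curve set is of the form $E(H,\gamma,h)$, where $H\leq G$, $0\neq\gamma\in\Gamma_H$, and $h\geq h(H)$. This is the $G$-set $G/H$ whose base point has class $\gamma$ and genus $1+|H|(h-1)$.

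For an element $x$ of a curve set and subgroups $L\leq K$, we have
\begin{equation}\label{mackey}
\|\gamma(Kx)\|=[K:K_x]\,\|\gamma(x)\|,\qquad
\pi^*\gamma(Kx)=\sum_{Lx'\subset Kx}\gamma(Lx').
\end{equation}
The sum is over the $L$-orbits in $Kx$. The second formula follows by base change from the decomposition $X_L\times_{X_K}X_{K_x}=\bigsqcup_{Lx'\subset Kx}X_{L_{x'}}$.

\subsection{Stable pairs}\label{pairs}

Let $Y$ be a smooth projective threefold. A stable pair \cite{pt} is a section $\OO_Y\to F$ of a pure one-dimensional sheaf with zero-dimensional cokernel. Stable pairs have no nontrivial automorphisms. Those with $\chi(F)=n$ and $[F]=\gamma$ form a projective scheme $P_n(Y,\gamma)$, with a universal pair $\mathbb{I}=[\OO\to\mathbb{F}]$. By \cite{pt,ht}, the Atiyah class defines a perfect obstruction theory with virtual tangent complex
\[
T^{\vir}=R\mathrm{pr}_*R\mathcal{H}om(\mathbb{I},\mathbb{I})_0[1],
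\]
where $\mathrm{pr}$ is the projection to $P_n(Y,\gamma)$. We put $\mathcal{D}:=\det R\mathrm{pr}_*\mathbb{F}$.

If $Y$ is Calabi--Yau, then the virtual dimension is zero. In this case we set
\[
\PT_Y:=\sum_{n,\gamma}(-1)^n\deg\,[P_n(Y,\gamma)]^{\vir}\,q^nv^\gamma\in R(Y).
\]

\subsection{GV invariants}

Let $Y$ be Calabi--Yau. The GV invariants are defined by the identity
\begin{align*}
\mathrm{GW}_Y&:=\sum_{g\geq 0,\,\gamma\neq 0}\deg\,[\overline{M}_g(Y,\gamma)]^{\vir}\,u^{2g-2}v^\gamma\\
&\phantom{:}=\sum_{g\geq 0,\,\gamma\neq 0}n_{g,\gamma}(Y)\sum_{k\geq 1}\frac1k\Big(2\sin\frac{ku}{2}\Big)^{2g-2}v^{k\gamma},
\end{align*}
where $\overline{M}_g(Y,\gamma)$ is the moduli stack of connected stable maps. We use the following three results.

\begin{thm}\label{input}
Let $Y$ be a smooth projective Calabi--Yau threefold.

(a) \textup{(Ionel--Parker \cite{ip})} The numbers $n_{g,\gamma}(Y)$ are integers.

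(b) \textup{(Doan--Ionel--Walpuski \cite{diw})} For each $\gamma$, only finitely many of them are nonzero.

(c) \textup{(Pardon \cite{pa})} The coefficient of each $v^\gamma$ in $\PT_Y$ is the expansion of a rational function of $q$, and $\PT_Y=\exp(\mathrm{GW}_Y)$ after the substitution $q=e^{iu}$.
\end{thm}

Let $\UU(Y)\subset R(Y)$ be the multiplicative group of series $\Exp\big(\sum_{\gamma\neq 0}f_\gamma v^\gamma\big)$ with all $f_\gamma\in y^{-1}\Z[y]$. Theorem \ref{input} gives
\begin{equation}\label{gvform}
\PT_Y=\Exp\Big(\sum_{g,\gamma}n_{g,\gamma}(Y)\,y^{g-1}v^\gamma\Big)\in\UU(Y).
\end{equation}

\subsection{Localization for finite groups}

Let a finite group $W$ act on a projective scheme $M$ with an equivariant perfect obstruction theory. For $w\in W$, decompose $T^{\vir}|_{M^w}=\bigoplus_\zeta T_\zeta$ according to the eigenvalues of $w$. The summand $T_1$ defines a perfect obstruction theory on the fixed scheme $M^w$. For $\zeta\neq 1$, let $c_\zeta$ be the multiplicative characteristic class associated to the invertible power series $1-\zeta^{-1}e^{-x}$.

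Let $\mathcal{L}$ be an equivariant line bundle on $M$, and let $w$ act on $\mathcal{L}|_{M^w}$ by the locally constant scalar $\varepsilon_w$. The virtual Kawasaki formula of Tonita \cite{to}, applied to $[M/W]$, reads
\begin{equation}\label{kawasaki}
\chi\big([M/W],\OO^{\vir}\otimes\mathcal{L}\big)
=\frac{1}{|W|}\sum_{w\in W}\int_{[M^w]^{\vir}}
\frac{\varepsilon_w\ch(\mathcal{L})\td(T_1)}{\prod_{\zeta\neq 1}c_\zeta(T_\zeta)}.
\end{equation}
The left hand side is an integer. For trivial $W$, this is the virtual Riemann--Roch theorem \cite{fg}.

We also use Siebert's theorem \cite{si}: the virtual class of a projective scheme depends only on the scheme and on the $K$-theory class of its virtual tangent complex.

\section{The elementary series}\label{elem}

This section collects the arithmetic properties of the local series that we need, and recalls the definition of the integers $e_{g,\gamma}$.

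\subsection{Local GV invariants}

For a partition $\rho$, let $P_\rho:=\prod_{j}(2-q^j-q^{-j})$, where $j$ runs through the hook lengths of $\rho$ with multiplicity. Following \cite{bp,ip}, define for $g\geq 0$
\[
Z_g(t):=\sum_\rho P_\rho^{\,g-1}\,t^{|\rho|}=1+y^{g-1}t+\cdots\in\Z((q))[[t]].
\]
Part (a) of the following lemma is known from \cite{ip}; we include the short proof.

\begin{lemma}\label{local}
(a) There are integers $\ell^h_{g,k}$, with finitely many nonzero for each pair $(g,k)$, such that
\[
Z_g(t)=\Exp\Big(\sum_{k\geq 1}\sum_{h\geq g}\ell^h_{g,k}\,y^{h-1}t^k\Big).
\]
We put $\ell^h_{g,k}=0$ for $h<g$. In particular, $\log Z_g=O(u^{2g-2})$ for $q=e^{iu}$.

(b) The integer $(h-1)\ell^h_{g,k}$ is a multiple of $g-1$.

(c) If $p$ is a prime which does not divide $k$ and $g,h\geq 1$, then
\[
\ell^{1+p(h-1)}_{1+p(g-1),k}\equiv\ell^h_{g,k}\pmod p.
\]
\end{lemma}

\begin{proof}
First let $g=0$. Evaluate Schur functions at $(q^{1/2},q^{3/2},\ldots)$. The hook formula gives $s_\rho s_{\rho^t}=(-1)^{|\rho|}P_\rho^{-1}$. By the dual Cauchy identity,
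\[
Z_0(t)=\prod_{i,j\geq 1}(1-tq^{i+j-1})=\Exp(t/y).
\]
This proves (a) for $g=0$, and (b) is trivial in this case.

Now let $g\geq 1$. Write $Z_g=\Exp\big(\sum_k L_{g,k}t^k\big)$. The map $\Exp$ is a bijection from $t\Z[q^{\pm1}][[t]]$ to $1+t\Z[q^{\pm1}][[t]]$ which commutes with $q\mapsto q^{-1}$. Hence $L_{g,k}\in\Z[y]$. Write $t\partial_t\log Z_g=\sum_k C_{g,k}t^k$. Then $C_{g,k}\in y^{g-1}\Z[y]$, and M\"obius inversion gives
\begin{equation}\label{inv}
k\,L_{g,k}=\sum_{j\mid k}\mu(j)\,\psi_j C_{g,k/j}.
\end{equation}
Since $y$ divides $\psi_jy$, the polynomial $L_{g,k}$ is divisible by $y^{g-1}$. This proves (a).

For (b), let $D:=q\partial_q$. We have $DZ_g\equiv 0$, and so $D\log Z_g\equiv 0$, modulo $g-1$. Since $D\psi_j=j\psi_jD$, the coefficient of $t^k$ in $D\log Z_g$ is $\sum_{j\mid k}\psi_j(DL_{g,k/j})$. By induction on $k$,
\[
DL_{g,k}=\sum_{h\geq 2}(h-1)\,\ell^h_{g,k}\,y^{h-2}(q^{-1}-q)\equiv 0\pmod{g-1}.
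\]
The lowest term of $y^{h-2}(q^{-1}-q)$ is $\pm q^{1-h}$, so (b) follows by descending induction on $h$.

For (c), put $\tilde g:=1+p(g-1)$. We have $P_\rho^{\,p}\equiv\psi_pP_\rho$ modulo $p$, and therefore $C_{\tilde g,j}\equiv\psi_pC_{g,j}$ for all $j$. As $k$ is invertible modulo $p$, formula \eqref{inv} gives $L_{\tilde g,k}\equiv\psi_pL_{g,k}$. We conclude using $\psi_py\equiv y^p$.
\end{proof}

\subsection{The Ionel--Parker counts}

Let $Y$ be Calabi--Yau. By Lemma \ref{local}(a), the series $Z_g(v^\gamma)$ lie in $\UU(Y)$. If $F\in\UU(Y)$, then the coefficients of $F-1$ of least degree lie in $y^{-1}\Z[y]$, which has basis $(y^{g-1})_{g\geq 0}$. By induction on the degree, $F$ is a product of integer powers of the $Z_g(v^\gamma)$ in a unique way, with finitely many factors in each degree. In view of \eqref{gvform}, we may define integers $e_{g,\gamma}(Y)$ by
\begin{equation}\label{edef}
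\PT_Y=\prod_{g\geq 0,\,\gamma\neq 0}Z_g(v^\gamma)^{e_{g,\gamma}(Y)}.
\end{equation}
By Theorem \ref{input}(c), these are the counts of \cite{ip}. Comparing \eqref{edef} with \eqref{gvform} gives
\begin{equation}\label{ne}
n_{h,\beta}(Y)=\sum_{k\geq 1}\ \sum_{k\gamma=\beta}\ \sum_{g\geq 0}\ell^h_{g,k}\,e_{g,\gamma}(Y).
\end{equation}

\section{The Burnside congruences}\label{burn}

Subsection \ref{lab} introduces a graded form of the Burnside ring. In Subsection \ref{fix}, we show that it contains the stable pair series of the quotients $X_K$. In Subsection \ref{cs}, we show that it contains the series attached to a curve set.

\subsection{Integral families}\label{lab}

A \textit{family} is a collection $F=(F^K)_{K\leq G}$ with $F^K\in R(X_K)$ which is compatible with the isomorphisms $X_K\cong X_{sKs^{-1}}$ induced by elements $s\in G$. Families form a ring under componentwise multiplication, and this ring is complete for the filtration by weight. The main example is
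\[
\PT:=(\PT_{X_K})_{K\leq G}.
\]

Put $\Lambda_K:=\Z\times\Gamma_K$. For $\lambda=(n,\gamma)\in\Lambda_K$, write $z^\lambda:=q^nv^\gamma$, and let $F^K_\lambda$ be the coefficient of $z^\lambda$ in $F^K$. For $L\leq K$, put $\pi^*\lambda:=([K:L]\,n,\pi^*\gamma)\in\Lambda_L$. The \textit{bidegree} of $\lambda$ is $(|K|\,n,\|\gamma\|)$; it is preserved by $\pi^*$.

A \textit{labelled set} is a $G$-set $S$ with $G$-equivariant labels $\lambda(x)\in\Lambda_{G_x}$, such that for every $d$ only finitely many elements have both entries of their bidegree at most $d$. Its \textit{family of marks} is given by
\[
F^K=\sum_{x\in S^K}z^{\pi^*\lambda(x)}.
\]
We call a family \textit{integral} if it is the difference of the families of marks of two labelled sets.

For $K\leq G$ and $\lambda\in\Lambda_K$, let $W(K,\lambda)$ be the stabilizer of $\lambda$ in $N_G(K)/K$. For $w\in W(K,\lambda)$, let $K\langle w\rangle\leq N_G(K)$ be the preimage of the cyclic group generated by $w$. The following is a labelled version of Dress's congruences for the Burnside ring, see \cite[Section 1.3]{td} and \cite{bo}.

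\begin{lemma}\label{dress}
A family $F$ is integral if and only if, for all $K\leq G$ and $\lambda\in\Lambda_K$,
\begin{equation}\label{dresseq}
\sum_{w\in W(K,\lambda)}\ \sum_{\substack{\lambda'\in\Lambda_{K\langle w\rangle}\\ \pi^*\lambda'=\lambda}}F^{K\langle w\rangle}_{\lambda'}\equiv 0\pmod{|W(K,\lambda)|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be the family of marks of $S$. The group $W(K,\lambda)$ acts on the finite set of those $x\in S^K$ with $\pi^*\lambda(x)=\lambda$. The inner sum in \eqref{dresseq} is the number of fixed points of $w$ on this set. The left hand side is therefore $|W(K,\lambda)|$ times the number of orbits.

Conversely, assume \eqref{dresseq}. We treat one bidegree at a time; there are finitely many pairs $(K,\lambda)$ in each. Among those with $F^K_\lambda\neq 0$, choose one with $|K|$ maximal. Then \eqref{dresseq} says that $|W(K,\lambda)|$ divides $F^K_\lambda$. Consider the labelled set $G/K$ whose base point has label $\lambda$. Its family of marks has coefficient $|W(K,\lambda)|$ at $(K,\lambda)$ and at the conjugates of this pair. All its other nonzero coefficients occur at subgroups of smaller order. We subtract a suitable multiple of it and repeat.
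\end{proof}

\begin{lemma}\label{group}
The integral families whose weight zero part is $1$ form a group under multiplication.
\end{lemma}

\begin{proof}
Label the product of two labelled sets by the sum of the pullbacks of the labels. Its family of marks is the product of the two families of marks. Thus integral families form a subring. Each congruence \eqref{dresseq} involves a single weight, so this subring is closed for the weight filtration. It therefore contains $F^{-1}=\sum_{j\geq 0}(1-F)^j$.
\end{proof}

\subsection{Localization for stable pairs}\label{fix}

The next result holds without the Calabi--Yau condition. For a smooth projective threefold $Y$, put
\[
\chi_{n,\gamma}(Y):=(-1)^n\chi\big(P_n(Y,\gamma),\OO^{\vir}\otimes\mathcal{D}\big).
\]
If $Y$ is Calabi--Yau, then by virtual Riemann--Roch this is the coefficient of $q^nv^\gamma$ in $\PT_Y$.

\begin{prop}\label{smith}
Let a finite group $W$ act freely on a smooth projective threefold $Y$, and let $\gamma\in\Gamma(Y)$ be invariant. For $w\in W$ of order $m$, let $\pi:Y\to Y/\langle w\rangle$ be the quotient map, and put
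\[
\chi(w):=\sum_{mn'=n,\ \pi^*\gamma'=\gamma}\chi_{n',\gamma'}\big(Y/\langle w\rangle\big).
\]
Then $\sum_{w\in W}\chi(w)$ is divisible by $|W|$.
\end{prop}

\begin{proof}
The group $W$ acts on $M:=P_n(Y,\gamma)$. Since stable pairs have no automorphisms, the universal pair has a canonical equivariant structure. The line bundle $\mathcal{D}$ is thus equivariant, and so is the obstruction theory, by naturality of the Atiyah class. We compute the term of $w$ in \eqref{kawasaki} for $\mathcal{L}=\mathcal{D}$. Put $Y':=Y/\langle w\rangle$.
\smallskip

\textbf{Step 1.} A family of pairs on $Y$ which is fixed by $w$ has a unique $\langle w\rangle$-linearization compatible with its section. It therefore descends along the \'etale cover $\pi$. Flatness and stability can be checked after this cover. We obtain an isomorphism of schemes
\[
M^w\cong\bigsqcup_{mn'=n,\ \pi^*\gamma'=\gamma}P_{n'}(Y',\gamma'),
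\]
under which $\mathbb{I}$ is the pullback of the universal pair $\mathbb{I}'=[\OO\to\mathbb{F}']$ of $Y'$. Let $T'$ and $\mathcal{D}'$ be the virtual tangent complex and the determinant line bundle of the right hand side.
\smallskip

\textbf{Step 2.} Decompose $\pi_*\OO_Y=\bigoplus_{\zeta^m=1}L_\zeta$ into eigensheaves. The $L_\zeta$ are torsion line bundles, and $L_1=\OO_{Y'}$. By the projection formula, the eigenspace decompositions over $M^w$ are
\begin{align*}
T^{\vir}|_{M^w}&=\bigoplus_\zeta R\mathrm{pr}_*\big(R\mathcal{H}om(\mathbb{I}',\mathbb{I}')_0\otimes L_\zeta\big)[1],\\
R\mathrm{pr}_*\mathbb{F}|_{M^w}&=\bigoplus_\zeta R\mathrm{pr}_*(\mathbb{F}'\otimes L_\zeta).
\end{align*}
In particular $T_1=T'$. By Siebert's theorem, $[M^w]^{\vir}$ is the usual virtual class of the spaces $P_{n'}(Y',\gamma')$.

By Grothendieck--Riemann--Roch, the summands in each of the two decompositions all have the same rational Chern character. Hence
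\[
\ch(T_\zeta)=\ch(T'),\qquad c_1(\mathcal{D})=m\,c_1(\mathcal{D}'),\qquad
\varepsilon_w=\prod_{\zeta^m=1}\zeta^{n'}=(-1)^{n-n'}.
\]

\textbf{Step 3.} Since $\prod_{\zeta^m=1}(1-\zeta^{-1}e^{-x})=1-e^{-mx}$, the class $\td(T_1)/\prod_{\zeta\neq 1}c_\zeta(T_\zeta)$ is the multiplicative class of $T'$ associated to
\[
\frac{x}{1-e^{-mx}}=\frac1m\cdot\frac{mx}{1-e^{-mx}}.
\]
Let $r$ be the rank of $T'$. Up to the sign $\varepsilon_w$, the codimension $i$ part of the integrand in \eqref{kawasaki} is therefore $m^{i-r}$ times that of $\ch(\mathcal{D}')\td(T')$. Only $i=r$ contributes to the integral. The term of $w$ is thus
\[
\sum_{n',\gamma'}(-1)^{n-n'}\int_{[P_{n'}(Y',\gamma')]^{\vir}}\ch(\mathcal{D}')\td(T')=(-1)^n\chi(w).
\]
The proposition follows because the left hand side of \eqref{kawasaki} is an integer.
\end{proof}

The rescaling in Step 3 is the one in Nori's proof of the Riemann--Roch theorem by cyclic permutations \cite{no}.

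\begin{prop}\label{ptint}
The family $\PT$ is integral.
\end{prop}

\begin{proof}
The group $W(K,\lambda)$ acts freely on $X_K$. The congruence \eqref{dresseq} for $\PT$ is Proposition \ref{smith} for this action.
\end{proof}

\subsection{The family of a curve set}\label{cs}

For a curve set $E$, define a family $Z_E$ by
\[
Z_E^K:=\prod_{Kx\in K\backslash E}Z_{g(Kx)}\big(v^{\gamma(Kx)}\big)\in\UU(X_K).
\]
We extend this definition multiplicatively to virtual curve sets. The resulting product converges by \eqref{mackey}. By the uniqueness of the factorization \eqref{edef}, the formula in Theorem \ref{main} is equivalent to
\begin{equation}\label{goal}
\PT=Z_{\EE}.
\end{equation}

\begin{prop}\label{eint}
For every curve set $E$, the family $Z_E$ is integral.
\end{prop}

\begin{proof}
We use multiplicative induction of $G$-sets. By Lemma \ref{group}, we may assume that $E=E(H,\gamma,h)$. For every partition $\rho$, choose a set $A_\rho$ with a function $n:A_\rho\to\Z$ such that $A_\rho(q):=\sum_{a\in A_\rho}q^{n(a)}$ lies in $\Z((q))$ and
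\[
A_\rho(q)\equiv P_\rho^{\,h-1}\pmod{|G|}.
\]
Let $S$ be the set of functions $f:G\to\bigsqcup_\rho A_\rho$ such that the partition indexing $f(s)$ depends only on the coset $x=sH\in E$. Denote this partition by $\rho_x$. The group $G$ acts on $S$ by left translation, and $S^K$ consists of the functions which factor through $K\backslash G$. For $f\in S^K$, put
\[
\lambda_K(f):=\Big(\sum_{Ks\in K\backslash G}n(f(s)),\ \sum_{Kx\in K\backslash E}|\rho_x|\,\gamma(Kx)\Big)\in\Lambda_K.
\]
By \eqref{mackey}, we have $\pi^*\lambda_K(f)=\lambda_L(f)$ for $L\leq K$. Label $f$ by $\lambda_{G_f}(f)$. A bound on the weight leaves finitely many choices of partitions, so $S$ is a labelled set.

For $x=sH$, the double coset $KsH$ contains $[G_x:K_x]$ right cosets of $K$. The mark of $S$ at $K$ is therefore
\[
\sum_{f\in S^K}z^{\lambda_K(f)}=\prod_{Kx\in K\backslash E}\ \sum_\rho A_\rho(q)^{[G_x:K_x]}\,v^{|\rho|\gamma(Kx)}.
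\]
Since $g(Kx)-1=[G_x:K_x](h-1)$, this is congruent to $Z_E^K$ modulo $|G|$. The conditions \eqref{dresseq} depend only on the reduction of a family modulo $|G|$, so they hold for $Z_E$.
\end{proof}

\section{The monodromy of stable maps}\label{mono}

The congruences of Section \ref{burn} do not detect whether a group is a quotient of a given surface group. In this section we introduce a second condition on families which does, and we verify it for $\PT$ and for $Z_E$.

\subsection{Admissible families}

Let $\mu(L,K)$ be the M\"obius function of the lattice of subgroups of $G$. For $J\leq K$, the sum $\sum_{J\leq L\leq K}\mu(L,K)$ is $1$ if $J=K$ and is $0$ otherwise.

Let $F$ be a family with $F^K\in\UU(X_K)$ for all $K$. The coefficients of $\log F^K$ are rational functions of $q$, so we may substitute $q=e^{iu}$. Define
\[
\Phi_K(F):=\sum_{L\leq K}\mu(L,K)\,\frac{|L|}{|K|}\ \pi_*\log F^L\Big|_{q=e^{iu}},
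\]
where $\pi_*v^\gamma:=v^{\pi_*\gamma}$.

\begin{defn}
A family $F$ is \textit{admissible} if it is integral and if, for all $K\leq G$, we have $F^K\in\UU(X_K)$ and $\Phi_K(F)=O\big(u^{2h(K)-2}\big)$.
\end{defn}

By Lemma \ref{group} and the identity $\Phi_K(FF')=\Phi_K(F)+\Phi_K(F')$, the admissible families form a group.

\subsection{Stable maps to the quotients}

\begin{prop}\label{ptadm}
The family $\PT$ is admissible.
\end{prop}

\begin{proof}
By \eqref{gvform} and Proposition \ref{ptint}, only the condition on $\Phi_K$ remains. By Theorem \ref{input}(c), we have $\log\PT_{X_L}=\mathrm{GW}_{X_L}$ for $q=e^{iu}$.

Let $f:C\to X_K$ be a connected stable map of genus $h$. The $K$-torsor $X\to X_K$ gives a homomorphism $\pi_1(C)\to K$. Let $I$ be its image, which is well defined up to conjugacy. In a family of nodal curves, the collapsing map from a nearby fibre to $C$ is surjective on fundamental groups. Hence the conjugacy class of $I$ is locally constant on the moduli stack, and $I$ is a quotient of $\pi_1(\Sigma_h)$.

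For $L\leq K$, composition with $\pi$ defines a morphism
\[
\bigsqcup_{\pi_*\gamma'=\gamma}\overline{M}_h(X_L,\gamma')\longrightarrow\overline{M}_h(X_K,\gamma).
\]
Its fibre over $f$ is the set of lifts of $f$, which has $|(K/L)^I|$ elements. Because $\pi$ is \'etale, this morphism is finite \'etale and compatible with the obstruction theories. The virtual class of the source is thus the pullback of that of the target.

It follows that, in $\Phi_K(\PT)$, the components with monodromy group $I$ are counted with the factor
\[
\sum_{L\leq K}\mu(L,K)\,\frac{|L|}{|K|}\,\big|(K/L)^I\big|
=\frac{1}{|K|}\sum_{s\in K}\ \sum_{s^{-1}Is\leq L\leq K}\mu(L,K).
\]
This vanishes unless $I=K$. If $I=K$, then $h\geq h(K)$.
\end{proof}

\subsection{Curve sets}

\begin{prop}\label{eadm}
For every curve set $E$, the family $Z_E$ is admissible.
\end{prop}

\begin{proof}
By Proposition \ref{eint}, it remains to bound $\Phi_K(Z_E)$. The orbit $Lx$ has $|L|/|L_x|$ elements, so
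\[
\Phi_K(Z_E)=\frac{1}{|K|}\sum_{x\in E}\ \sum_{L\leq K}\mu(L,K)\,|L_x|\,\log Z_{g(Lx)}\big(v^{\pi_*\gamma(Lx)}\big).
\]
Fix $x$. The quantities $|L_x|$, $g(Lx)$ and $\pi_*\gamma(Lx)$ depend on $L$ only through $L_x=L\cap K_x$.

Suppose first that $K_x\neq K$. For every $J\leq K_x$, the sum of $\mu(L,K)$ over all $L\leq K$ with $L\cap K_x\geq J$ is zero, because $J\neq K$. By descending induction on $J$, the sum over all $L$ with $L\cap K_x=J$ is zero as well. (This is Weisner's theorem.) Thus $x$ contributes nothing.

Suppose now that $K_x=K$. Then $K$ acts freely on $\Sigma_{g(x)}$ with quotient of genus $g(Kx)$, so $g(Kx)\geq h(K)$. If $g(x)\geq 1$, then $g(Lx)\geq g(Kx)$ for all $L\leq K$. If $g(x)=0$, then $K$ is trivial and $L=K$. In both cases, every term is $O(u^{2h(K)-2})$ by Lemma \ref{local}(a).
\end{proof}

\section{Proofs of the main results}\label{proofs}

We first construct the virtual curve set $\EE$. We then translate its existence into statements about GV invariants by means of \eqref{ne}.

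\subsection{The virtual curve set}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} Let $F\neq 1$ be an admissible family, and let $d>0$ be the least weight which occurs in $F-1$. For $\gamma\in\Gamma_K$, write $F^K_\gamma\in\Z((q))$ for the coefficient of $v^\gamma$ in $F^K$. Among the finitely many pairs $(K,\gamma)$ with $\|\gamma\|=d$ and $F^K_\gamma\neq 0$, choose one with $|K|$ maximal. Since $F^K\in\UU(X_K)$, there is a finite expansion
\[
F^K_\gamma=\sum_{h\geq 0}f_h\,y^{h-1},\qquad f_h\in\Z.
\]

Let $W$ be the stabilizer of $\gamma$ in $N_G(K)/K$. By \eqref{dresseq} and the maximality of $|K|$, all coefficients of the Laurent series $F^K_\gamma$ are divisible by $|W|$. The lowest term of $y^{h-1}$ is $\pm q^{1-h}$, so $|W|$ divides every $f_h$.

If $L$ is a proper subgroup of $K$, then all terms of $\pi_*\log F^L$ have weight at least $2d$. Hence the coefficient of $v^\gamma$ in $\Phi_K(F)$ is $F^K_\gamma$. Since $y^{h-1}=u^{2h-2}+\cdots$, admissibility gives $f_h=0$ for $h<h(K)$.
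\smallskip

\textbf{Step 2.} By Step 1, we may form the family
\[
F':=F\cdot\prod_{h\geq h(K)}Z_{E(K,\gamma,h)}^{-f_h/|W|}.
\]
It is admissible by Proposition \ref{eadm}. Let $E=E(K,\gamma,h)$. By \eqref{mackey}, for every $L\leq G$ we have
\[
Z_E^L=1+\sum_{x\in E^L}y^{g(Lx)-1}\,v^{\gamma(Lx)}+(\text{terms of weight}>d).
\]
At $(K,\gamma)$ and at its conjugates, the coefficient is $|W|\,y^{h-1}$. All other terms of weight $d$ occur at subgroups of order less than $|K|$.

Thus $F'-1$ has no terms of weight less than $d$, and its coefficients at $(K,\gamma)$ and at the conjugates of this pair vanish. Its remaining coefficients of weight $d$ at subgroups of order at least $|K|$ are those of $F$. After finitely many repetitions, no terms of weight $d$ remain.

We start with $F=\PT$, which is admissible by Proposition \ref{ptadm}, and carry out this procedure for one weight after another. This produces a virtual curve set $\EE$ which satisfies \eqref{goal}.
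\smallskip

\textbf{Step 3.} For uniqueness, we show that a nonzero virtual curve set has a nonzero orbit count. Among its terms of least weight, choose $E(H,\gamma,h)$ with $|H|$ maximal. Let $Hx$ be an orbit of genus $h$ and class $\gamma$ in any term. By \eqref{mackey}, that term has least weight and $H$ fixes $x$. By maximality $G_x=H$, so the term is $E(H,\gamma,h)$. The number of $H$-orbits of genus $h$ and class $\gamma$ is therefore a positive multiple of the coefficient of $E(H,\gamma,h)$.
\end{proof}

\subsection{The virtual Riemann--Hurwitz formula}

\begin{proof}[Proof of Theorem \ref{rh}]
Put $m_g:=m_g(G_\beta)$. For $x$ in $\EE$, let $\beta(x):=\pi^*\gamma(x)\in H_2(X,\Z)$. By \eqref{ne} and Theorem \ref{main} for the trivial subgroup,
\[
n_{g,\beta}(X)=\sum_{k\geq 1}\ \sum_{x\in\EE,\ k\beta(x)=\beta}\ell^g_{g(x),k}.
\]
For fixed $k$, the elements $x$ in this sum are permuted by $G_\beta$, and their stabilizers lie in $G_\beta$. So $n_{g,\beta}(X)$ is an integer combination of numbers $[G_\beta:H]\,\ell^g_{g',k}$, where $H\leq G_\beta$ acts freely on $\Sigma_{g'}$. It suffices to prove that $|H|$ divides $m_g\ell$ whenever $\ell:=\ell^g_{g',k}$ is nonzero.

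If $g'=0$, then $H$ is trivial. If $g'=1$, then $g=1$ by Lemma \ref{local}(b), so $|H|$ divides $m_g$.

Let $g'\geq 2$. Then $g\geq g'$ by Lemma \ref{local}(a). Put $r:=\gcd(|H|,g-1)$. We claim that $r$ divides $m_g$. Let $p^i$ be a prime power dividing $r$, and choose a subgroup $P\leq H$ of order $p^i$. Since $P$ acts freely on $\Sigma_{g'}$, we have
\[
h(P)\leq 1+\frac{g'-1}{p^i}\leq 1+\frac{g-1}{p^i}.
\]
By Subsection \ref{surf}, the group $P$ acts freely on $\Sigma_g$. This proves the claim.

Finally, $|H|$ divides $g'-1$, which divides $(g-1)\ell$ by Lemma \ref{local}(b). Hence $|H|$ divides $r\ell$, and so it divides $m_g\ell$.
\end{proof}

\subsection{Quotients by groups of prime order}

\begin{proof}[Proof of Theorem \ref{cong}]
Every term of $\EE$ is either a free orbit or a fixed point. Let $a_{g,j}$ be the number of free orbits whose elements have genus $g$ and degree $j$. Such an orbit also has genus $g$ and degree $j$ on $X/G$. Let $b_{g,j}$ be the number of fixed points whose orbit has genus $g$ and degree $j$ on $X/G$. Then $b_{0,j}=0$, because $G$ does not act freely on $\Sigma_0$. On $X$, these fixed points have genus $1+p(g-1)$ and degree $pj$.

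In the following sums, $g$ is arbitrary and $jk=d$. Since $d$ is prime to $p$, Theorem \ref{main} and \eqref{ne} give
\begin{align*}
N_h(X,d)&=p\sum a_{g,j}\,\ell^h_{g,k},\\
N_h(X/G,d)&=\sum(a_{g,j}+b_{g,j})\,\ell^h_{g,k},\\
N_{1+p(h-1)}(X,pd)&\equiv\sum b_{g,j}\,\ell^{1+p(h-1)}_{1+p(g-1),k}\pmod p.
\end{align*}
In the last line we used that every free orbit contributes a multiple of $p$. All the integers $k$ are prime to $p$, so the theorem follows from Lemma \ref{local}(c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{am} P. Aspinwall, D. Morrison, \textit{Chiral rings do not suffice: $N=(2,2)$ theories with nonzero fundamental group}, Phys. Lett. B 334 (1994).

\bibitem{bea} A. Beauville, \textit{A Calabi--Yau threefold with non-abelian fundamental group}, in: New trends in algebraic geometry, London Math. Soc. Lecture Note Ser. 264, 1999.

\bibitem{bo} R. Boltje, \textit{A general theory of canonical induction formulae}, J. Algebra 206 (1998).

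\bibitem{br} T. Brazelton, \textit{Equivariant enumerative geometry}, Adv. Math. 461 (2025).

\bibitem{bp} J. Bryan, R. Pandharipande, \textit{The local Gromov--Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).

\bibitem{bpi} J. Bryan, S. Pietromonaco, \textit{Counting invariant curves: a theory of Gopakumar--Vafa invariants for Calabi--Yau orbifolds with an involution}, preprint, 2022.

\bibitem{td} T. tom Dieck, \textit{Transformation groups and representation theory}, Lecture Notes in Math. 766, Springer, 1979.

\bibitem{diw} A. Doan, E.-N. Ionel, T. Walpuski, \textit{The Gopakumar--Vafa finiteness conjecture}, arXiv:2103.08221.

\bibitem{fg} B. Fantechi, L. G\"ottsche, \textit{Riemann--Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).

\bibitem{ht} D. Huybrechts, R. Thomas, \textit{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

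\bibitem{ip} E.-N. Ionel, T. Parker, \textit{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).

\bibitem{kkv} S. Katz, A. Klemm, C. Vafa, \textit{M-theory, topological strings and spinning black holes}, Adv. Theor. Math. Phys. 3 (1999).

\bibitem{no} M. Nori, \textit{The Hirzebruch--Riemann--Roch theorem}, Michigan Math. J. 48 (2000).

\bibitem{pt} R. Pandharipande, R. Thomas, \textit{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).

\bibitem{pa} J. Pardon, \textit{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem{si} B. Siebert, \textit{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Aspects Math. E36, Vieweg, 2004.

\bibitem{to} V. Tonita, \textit{A virtual Kawasaki--Riemann--Roch formula}, Pacific J. Math. 268 (2014).

\end{thebibliography}

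\end{document}
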